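\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sw}{\mathsf w}
\newcommand{\sn}{\mathsf n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\bf Pair Condensation without Bose--Einstein Condensation\\
in a Bose Gas with Finite-Range Interaction}
\end{center}
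\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that a three-dimensional continuum Bose gas with a finite-range two-body potential can have a condensate of pairs and no one-particle condensate. The result holds in the thermodynamic limit at all sufficiently low temperatures. More generally, for each $k$ we give a class of potentials for which off-diagonal long-range order first appears in the $k$-particle density matrix. For $k=4$ the class contains central potentials.\\
{\bf AMS:} 82B10, 82B26, 82B21, 81V70
\end{abstract}

\noindent{\bf Contents}

\noindent
1. Introduction\\
2. Superstability\\
3. Absence of Lower-Order Condensation\\
4. The Molecular Condensate\\
5. Discussion\\
Appendix A: Examples\\
Appendix B: Random Guides\\
References

\section{Introduction}

Pairing theories of the Bose gas go back to the work of Valatin and Butler \cite{VB} and of Zubarev and Tserkovnikov \cite{ZT} in 1958. The latter authors introduced a truncated interaction, now called the \emph{Pair Boson Hamiltonian} (PBH). Its self-consistency equations have solutions in which pairs of bosons condense although single bosons do not \cite{IMV,PZ1}. Pul\'e and Zagrebnov \cite{PZ2} proved that these equations come from an exact variational formula for the pressure.

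The couplings of the PBH have infinite range and are inversely proportional to the volume. It therefore leaves open whether such a phase occurs for a Schr\"odinger Hamiltonian with a short-range two-body potential. Nozi\`eres and Saint James \cite{NSJ} argued that a dilute gas of bound pairs should have it, and that a true phase transition should separate it from the ordinary condensate. The same picture was developed for Feshbach resonances in \cite{RPW,RDSS}. In the terminology of Yang \cite{Ya}, one asks whether the smallest reduced density matrix with \emph{off-diagonal long-range order} (ODLRO) can be other than the one-particle one.

For lattice bosons with correlated or pair hopping there are variational and numerical results \cite{BKM,SDLM}, and exact paired eigenstates at special couplings \cite{Bu}. In the continuum, even ordinary condensation of the dilute gas in the thermodynamic limit was established only recently, in preprints of OpenAI \cite{O1,O2}. These concern repulsive potentials and the one-particle density matrix. We know of no proof of a pair condensate without a one-particle condensate for a continuum Bose gas with short-range forces.

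In this paper we give such a proof, for pairs and for clusters of any size. Like the PBH, our interaction combines a binding attraction with a weak stabilizing repulsion. Here, however, both are local potentials of finite range which do not depend on the volume.

We now define the model. Let $\Lambda$ be the three-dimensional torus of integer side $L$ and volume $V=L^3$. We identify the boson Fock space with $L^2(dX)$, where $X$ runs over the finite subsets of $\Lambda$ and $dX$ is $1/n!$ times Lebesgue measure on $n$-point sets. The Hamiltonian is
\begin{equation}\label{ham}
H=-\sum_i\nabla_i^2+\sum_{i<j}v(x_i-x_j),\qquad
v(x)=u\,\phi(x/\eps)+K^{-1}W(x).
\end{equation}
The function $W$ is even, bounded, non-negative and of finite range $R_0$, with $W(x)\ge1$ for $|x|\le2$. The function $\phi$ is an even square well with a hard core. Precisely, $\phi=+\infty$ on a finite union of closed balls, one of which is $\{|x|\le r_0\}$, and $\phi$ is bounded elsewhere. It vanishes for $|x|\ge1$, equals $-1$ on an open set $\Omega\subset\{|x|<1/2\}$ with smooth boundary, and is non-negative outside $\Omega$. Dirichlet conditions are imposed on the hard cores.

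We need two conditions on $\phi$, both purely classical. Fix an integer $k\ge1$ and put
\[
\phi_\delta(x)=\inf_{|y|\le\delta}\phi(x+y),\qquad
\cE_\delta(X)=\sum_{\{x,y\}\subset X}\phi_\delta(x-y)+\frac{k-1}2|X| .
\]
Two points are \emph{$\delta$-bonded} if $\phi_\delta(x-y)<0$. A \emph{$\delta$-molecule} of $X$ is a set of $k$ points of $X$ which are pairwise $\delta$-bonded and have no other $\delta$-bonds in $X$.
\begin{itemize}
\item[(A)] There are $c_0>0$ and $0<\delta_0<r_0/2$ such that, for $0\le\delta\le\delta_0$ and every finite $X\subset\RR^3$,
\[
\cE_\delta(X)\ge c_0\,\#\{x\in X:\ x\text{ lies in no $\delta$-molecule of }X\}.
\]
\item[(B)] The space $\cS$ of \emph{shapes}, that is, of unordered sets of $k$ pairwise $0$-bonded points with centre of mass zero, is non-empty and connected.
\end{itemize}

\begin{remark}\label{rem}\rm
In Appendix A we verify (A) and (B) for a potential with $k=2$ consisting of three hard cores and two wells, for a \emph{central} potential with $k=4$, and for a potential with any prescribed $k$. In each case $v$ is finite on a connected set, so molecules can dissociate and exchange their atoms. If $\phi\ge0$, both conditions hold with $k=1$.
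\end{remark}

We describe $k$ points with all differences in $\eps\Omega$ by $m=(r,s)$, where $r$ is the centre of mass, $s\in\eps\cS$ is the shape, and $dm=dr\,ds$. Let $\psi(s)>0$ be the normalized Dirichlet ground state of the internal kinetic energy on $\eps\cS$, and let $\eps^{-2}E$ be its eigenvalue. The wave function of a molecule at rest is $\chi(m)=V^{-1/2}\psi(s)$. We measure the chemical potential by $\kappa$, where
\begin{equation}\label{mu}
k\mu=-\binom k2u+\eps^{-2}E+\kappa .
\end{equation}
Let $Z$ be the grand-canonical partition function at inverse temperature $\beta$, and let $\la\,\cdot\,\ra$ be the Gibbs state. For a $j$-particle wave function $f$ put
\[
(a(f)\Psi)(X)=\int dY\,\overline{f(Y)}\,\Psi(X\cup Y).
\]
The $j$-particle density matrix is defined by $(f,\gamma^{(j)}f')=\la a^*(f')a(f)\ra$. Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm(A)} and {\rm(B)}. Choose successively $\kappa_0$ large, the integer $K$ large, $\eps$ small and $u$ large. Then there are $c,C,L_0>0$ such that, for all $\kappa\in[\kappa_0,2\kappa_0]$, $\beta\ge2$ and $L\ge L_0$,
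\begin{equation}\label{result}
\la N\ra\le CV,\qquad (\chi,\gamma^{(k)}\chi)\ge cV,\qquad
\|\gamma^{(j)}\|\le C\quad(1\le j<k).
\end{equation}
\end{theorem}

Thus a positive fraction of the particles belongs to a condensate of $k$-particle molecules, while every occupation number of lower order stays bounded. Since the bounds are uniform in $\beta$, they also hold in the ground state obtained as $\beta\to\infty$.

The proof has two steps. Divide $\Lambda$ into unit cubes, which we call \emph{boxes}. The first step gives exponential decay of the lower density matrices.

\begin{theorem}\label{decay}
Let the parameters be as in Theorem \ref{main} and let $j<k$. Suppose that $f$ is supported on configurations with points in the boxes $\Delta_1,\dots,\Delta_j$ respectively, repetitions being allowed, and $f'$ likewise in $\Delta'_1,\dots,\Delta'_j$. If $d$ is the Hausdorff distance between the two families of boxes, then
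\[
|\la a^*(f')a(f)\ra|\le Ce^{-d}\|f\|\,\|f'\| .
\]
\end{theorem}

The second step gives ODLRO for molecules at slightly different imaginary times. Write $\beta=p\tau$ with $p=\lfloor\beta\rfloor\ge2$, so that $1\le\tau<2$, and put $\cT=e^{-\tau(H-\mu N)}$.

\begin{theorem}\label{odlro}
With the parameters as in Theorem \ref{main},
\[
\Tr\big[\cT^{p-1}a^*(\chi)\,\cT a(\chi)\big]\ge cVZ .
\]
\end{theorem}

For Theorem \ref{odlro} we follow the strategy of \cite{O1,O2}: particles are displaced along a random route that avoids bad cells, and one averages over the route before taking a second moment. This strategy descends from the unpredictable paths of \cite{BPP,HM} and their use in \cite{AMMSS,GS}. Trace bounds for marked paths also occur in \cite{O2}, and exponential moment bounds for local particle numbers go back to Park \cite{Pa}.

Three further ingredients are needed here. We compare the attractive gas with a Poisson process of molecules, at a cost that does not depend on the binding energy. We sample all possible reconnections in advance, which reduces the problem to a model of matchings. Finally, a counting argument modulo $k$ yields Theorem \ref{decay}. No result of \cite{O1,O2} is used.

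Section \ref{S2} contains the path representation and the superstability estimates. Theorem \ref{decay} is proved in Section \ref{S3}, and Theorems \ref{odlro} and \ref{main} in Section \ref{S4}. In Section \ref{S5} we return to the PBH and state what remains open. The examples and the random paths are constructed in the appendices.

\section{Superstability}\label{S2}

From now on $c,C$ denote constants depending only on $\phi$ and $W$. A constant $C_\eps$ may also depend on $\kappa_0$ and $\eps$. No constant depends on $u$, $\beta$ or $L$. Bonds and the energies $\cE_\delta$ are measured in units of $\eps$. Condition (A) then holds on $\Lambda$ too, as one sees by applying it to large portions of a periodically extended configuration. Distances between boxes, and later between cells, are lattice distances in the maximum norm. Two of them are \emph{$*$-adjacent} if their distance is one.

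All operators in traces are compressed to the configurations allowed by the hard core. A box then contains at most $C_\eps$ particles. Hence $\|a(f)\|\le C_\eps\|f\|$ if $f$ describes at most $k$ particles in a bounded number of boxes. H\"older's inequality in an eigenbasis of $\cT$ gives, for any bounded $B$,
\begin{equation}\label{logc}
Z^{-1}\Tr[\cT^{p-1}B^*\cT B]\le\la B^*B\ra^{1-1/p}\la BB^*\ra^{1/p}.
\end{equation}

A \emph{leg} is a continuous path $[0,\tau]\to\Lambda$. Legs carry Wiener measure with generator $\nabla^2$ and Lebesgue distributed starting point. On finite sets $\omega$ of legs we define $d\omega$ in the same way as $dX$. The Feynman--Kac formula \cite{Gi} reads
\begin{equation}\label{FK}
(\Psi',\cT\Psi)=\int d\omega\,w(\omega)\,\overline{\Psi'(\omega(\tau))}\,\Psi(\omega(0)),
\end{equation}
where
\[
w(\omega)=\exp\Big\{\tau\mu|\omega|-\int_0^\tau\sum_{i<j}v(\omega_i(t)-\omega_j(t))\,dt\Big\}.
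\]
Thus $\PP(d\omega)=Z^{-1}w(\omega)\cT^{p-1}(\omega(0),\omega(\tau))\,d\omega$ is a probability measure. Under it, $\omega(0)$ has the Gibbs distribution of positions.

For a path lifted to $\RR^3$, let $D$ be its maximal distance from its starting point. Let $\sn$ be one plus the number of successive unit displacements that it completes. The path visits at most $C\sn$ boxes, and for Brownian motion $\sn$ has all exponential moments.

Fix $\delta=\delta_0/3$. Join two legs if they are $2\delta$-bonded at some time. The resulting classes are the \emph{components} of $\omega$. A component is \emph{regular} if it has $k$ legs which are pairwise $2\delta$-bonded at all times. It is \emph{perfect} if they are pairwise $0$-bonded at all times. A component that is not perfect is \emph{exceptional}, and so are its legs and the boxes they visit. Different components do not attract each other, so
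\begin{equation}\label{split}
w(\omega)\le w(A)\,w(\omega\setminus A)\qquad\text{if $A$ is a union of components.}
\end{equation}

A set of $k$ legs which are pairwise $0$-bonded at all times is a \emph{molecular leg}. Its centre of mass is used to define $D$, $\sn$ and the boxes it visits. By (\ref{mu}), the measure $w(A)\,dA$ on molecular legs, with $W$ omitted, is
\begin{equation}\label{ell}
\mathfrak l=e^{\tau\kappa}\,h(r,r')\,q(s,s')\,dm\,dm'\,\BB_{mm'} .
\end{equation}
Here $h$ is the kernel of $e^{\tau\nabla^2/k}$, and $q$ is the internal Dirichlet heat kernel at time $\tau$, multiplied by $e^{\tau E/\eps^2}$. The probability measure $\BB_{mm'}$ is the product of a Brownian bridge for the centre of mass and a bridge for the shape.

By (B) the internal ground state is simple, and the gap above it is of order $\eps^{-2}$. Hence, as $\eps\to0$,
\begin{equation}\label{gap}
\|q-\psi\otimes\psi\|_{L^2}\to0,\qquad
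\frac{q(s,s')}{\psi(s)\psi(s')}\to1 ,
\end{equation}
the second limit being uniform for $s/\eps$ and $s'/\eps$ in a compact subset of $\cS$.

Our basic estimate removes a union of components. Let $F\ge0$ be a function of finite sets of legs, and let $\cK_F$ be the operator obtained from (\ref{FK}) on replacing $w$ by $Fw$. Let $g:\Lambda\to[0,1]$ be positive at the ends of all $A$ with $F(A)>0$. Put
\[
g(X)=\prod_{x\in X}g(x),\qquad G(X)=\prod_{x\in X}(1+g(x)),\qquad
\widetilde\cK_F(Y,X)=\frac{\cK_F(Y,X)}{\sqrt{g(X)g(Y)}} .
\]
We write $\|\cdot\|_p$ for Schatten norms.

\begin{lemma}\label{remove}
Multiply $w(\omega)$ in (\ref{FK}) by $\sum_AF(A)$, the sum being over the unions of components of $\omega$. The resulting kernel is bounded pointwise by that of an operator $\Gamma_F$ with
\[
\|\Gamma_F\|_p\le\|G\|\,\|\widetilde\cK_F\|_2\,Z^{1/p}.
\]
Moreover $\EE\sum_AF(A)\le\|\widetilde\cK_F\|_2\,\la G^2\ra^{1/2}$.
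\end{lemma}

\begin{proof}
Let $(J\Psi)(X,X')=\sqrt{g(X)}\,\Psi(X\cup X')$, so that $J^*J=G$. Integrating over $\omega$ and summing over $A\subset\omega$ is the same as integrating independently over $A$ and $\omega\setminus A$. By (\ref{split}) we can therefore take $\Gamma_F=J^*(\widetilde\cK_F\otimes\cT)J$. Since $p\ge2$, we have $\|\widetilde\cK_F\otimes\cT\|_p\le\|\widetilde\cK_F\|_2Z^{1/p}$. This gives the first bound.

Let $p'=p/(p-1)\le2$. The Araki--Lieb--Thirring inequality \cite{Ar} states that $\Tr(A^{1/2}BA^{1/2})^{p'}\le\Tr A^{p'}B^{p'}$ for $A,B\ge0$. It gives
\[
\|J\cT^{p-1}J^*\|_{p'}\le(\Tr G^{p'}\cT^p)^{1/p'}\le Z^{1/p'}\la G^2\ra^{1/2}.
\]
Now apply H\"older's inequality to $Z^{-1}\Tr[(\widetilde\cK_F\otimes\cT)J\cT^{p-1}J^*]$.
\end{proof}

We call a random set of boxes or cells \emph{$\eta$-sparse} if it contains each fixed set $S$ with probability at most $\eta^{|S|}$. A union of $n$ such sets is $n\eta^{1/n}$-sparse.

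\begin{lemma}\label{exc}
For a set $S$ of boxes let $\cK_S=\cK_F$, where $F(A)=1$ if $A$ consists of exceptional components and visits exactly the boxes of $S$, and $F(A)=0$ otherwise. Given $\lambda,\eta>0$, $\kappa_0$ and $\eps$, the following hold for large $u$: $\|\cK_S\|_2\le e^{-\lambda|S|}$ for all $S$, and the exceptional boxes are $\eta$-sparse under $\PP$.
\end{lemma}

\begin{proof}
By (\ref{mu}),
\begin{equation}\label{wE}
w(A)\le C_\eps^{|A|}\exp\Big\{-u\int_0^\tau\cE_0(A(t))\,dt\Big\},\qquad\cE_0\ge0 .
\end{equation}
The kernel $\cK_S(Y,X)$ is thus at most $C_\eps^{|X|}$ times a permanent of free heat kernels. A permanent is at most the product of its row sums, and these are bounded because of the hard core. Hence $\sup\cK_S\le C_\eps^{|S|}$. For the first assertion it suffices to prove that $\iint\cK_S\le e^{-\lambda|S|}$ for arbitrary $\lambda$ and large $u$.

Divide $[0,\tau]$ into intervals of length $t_0$. Let $\mathsf f$ count the successive displacements of size $\delta\eps/2$ that a leg completes, the count being restarted in each interval and then summed. We claim that if $A$ is a union of non-regular components and $w(A)>0$, then
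\begin{equation}\label{count}
|A|\le C\sum_A\mathsf f+\frac C{t_0}\int_0^\tau\cE_0(A(t))\,dt .
\end{equation}
Fix an interval. Call a leg fast if it completes a displacement there, and slow otherwise. Let $Y$ be the positions of the slow legs at the start of the interval. Their differences change by less than $\delta\eps$, and a particle attracts at most $C$ others. So throughout the interval
\[
\cE_0(A(t))+C\,\#\{\text{fast legs}\}\ge\cE_\delta(Y)\ge\cE_{3\delta}(Y).
\]
By (A), all but $C\cE_\delta(Y)$ slow legs lie in a set that is both a $\delta$-molecule and a $3\delta$-molecule of $Y$. Such a set remains a $2\delta$-molecule of $A(t)$ throughout the interval, unless a fast leg comes within $\eps$ of it. By the hard core, the number of slow legs affected in this way is at most $C$ times the number of completed displacements. A leg that escapes all these exceptions in every interval belongs to a regular component. Summing over the intervals proves (\ref{count}).

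Now split $A$ into its non-regular and its regular components. Use (\ref{wE}), (\ref{count}) and $|S|\le C\sum_A\sn$, and then drop all constraints between components. For any $\lambda'>0$ and $u\ge C\lambda'/t_0$ we obtain
\[
\iint\cK_S\le e^{(-\lambda+\zeta_1+\zeta_2)|S|},\qquad
\zeta_1=C_\eps e^{-\lambda'}\,\EE_{\rm BM}\,e^{C\lambda\sn+C\lambda'\mathsf f}.
\]
Here $\zeta_2$ is the integral of $C_\eps^k\exp\{C\lambda\sum\sn-u\int\cE_0\}$ over the regular but not perfect components with a leg starting in a given box.

In one interval, $n$ displacements have probability at most $(Ce^{-c\eps^2/t_0})^n$. Hence $\EE_{\rm BM}\,e^{2C\lambda'\mathsf f}\to1$ as $t_0\to0$. Taking $\lambda'$ large and then $t_0$ small, we get $\zeta_1\le1$.

A Brownian motion that leaves the smooth set $\eps\Omega$ before time $\tau$ almost surely spends a positive time outside it. During that time $\cE_0\ge1$. So $\zeta_2\to0$ as $u\to\infty$, by dominated convergence. The same argument applies along any convergent sequence of values of $\tau$, which makes the convergence uniform in $\tau\in[1,2]$. This proves the first assertion.

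Suppose that all boxes of $S_0$ are exceptional. The exceptional components visiting $S_0$ visit a set $S\supset S_0$, each $*$-connected part of which meets $S_0$. There are at most $C^n$ such sets of size $n$. By Lemma \ref{remove} with $g=1_S$, each occurs with probability at most $C_\eps^{|S|}e^{-\lambda|S|}$. Summation proves the second assertion.
\end{proof}

Let $\QQ$ be the Poisson process of molecular legs with intensity
\[
K\,h(r,r')\,q(s,s')^2\,dm\,dm'\,\BB_{mm'} .
\]
Its centres of mass are Brownian motions, independent of the shapes. By (\ref{gap}) their density is at most $2K$ for small $\eps$. Let $\omega_S$ be the set of perfect components visiting $S$, or under $\QQ$ the set of molecular legs visiting $S$. Let $N_\Delta$ be the number of particles in the box $\Delta$.

\begin{lemma}\label{compare}
Let $\kappa_0,K\ge1$. For small $\eps$ and then large $u$, every set $S$ of boxes and every $F\ge0$ satisfy
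\begin{equation}\label{PQ}
\EE F(\omega_S)\le e^{C\kappa_0^5K|S|}\big(\EE_\QQ F(\omega_S)^2\big)^{1/2}.
\end{equation}
Moreover, for $0\le f_\Delta\le1$,
\begin{equation}\label{super}
\Big\la\exp\sum_\Delta f_\Delta N_\Delta\Big\ra\le\exp\Big\{C\kappa_0^5K\sum_\Delta f_\Delta\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $b$ be the maximum of $|S|^{-1}\log\la e^{N_S}\ra$ over non-empty $S$, where $N_S=\sum_{\Delta\in S}N_\Delta$. Decomposing $f$ into level sets and using H\"older's inequality, we get
\begin{equation}\label{b}
\Big\la\exp\sum f_\Delta N_\Delta\Big\ra\le\exp\Big\{b\sum f_\Delta\Big\}.
\end{equation}
Extend $F$ by zero to all $A$ that do not consist of perfect components visiting $S$. We apply Lemma \ref{remove} with $g=g_0e^{-d(\Delta,S)}$ on $\Delta$, where $g_0\le1/2$ is a constant to be chosen. By (\ref{b}), $\la G^2\ra\le e^{Cg_0b|S|}$.

The two end configurations of $A$ split uniquely into molecules $m_i$ and $m'_i$, $1\le i\le n$. So $\cK_F$ is a sum over the bijections $\sigma$ between them. We drop the repulsive part of $\phi$ between molecules and write $U$ for the time integral of the $W$-energy of $A$. The Cauchy--Schwarz inequality over $\sigma$ and the bridges gives $\widetilde\cK_F^2\le\cK'\cK''$, where
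\begin{align*}
\cK'&=\sum_\sigma\int F^2\prod_iKhq^2\,d\BB,\\
\cK''&=\sum_\sigma\int e^{-2U}\prod_i
\frac{e^{2\tau\kappa}\,h\,1(\text{leg $i$ visits }S)}{K\,g(m_i)\,g(m'_{\sigma i})}\,d\BB .
\end{align*}
By the definition of $\QQ$, $\iint\cK'\le e^{CK|S|}\EE_\QQ F(\omega_S)^2$. We now bound $\cK''$ uniformly.

Suppose that $n_\Delta=t_\Delta K$ molecular legs start in $\Delta$, and let $U_\Delta$ be the part of $U$ among them. Then
\begin{equation}\label{crowd}
U_\Delta+\sum_{i\text{ starts in }\Delta}D_i^2\ge n_\Delta\big(c\,t_\Delta^{2/5}-C\big).
\end{equation}
Indeed, this is trivial if $t_\Delta\le1$ or if half of these legs have $D_i>t_\Delta^{1/5}$. Otherwise half of them stay within $Ct_\Delta^{3/5}$ boxes. At each time at least $cn_\Delta^2t_\Delta^{-3/5}-n_\Delta$ pairs then share a box, and each such pair has energy at least $1/K$.

For a small $c_1>0$, Brownian bridges satisfy $h(r,r')\int e^{c_1D^2}d\BB\le Ce^{-c_1|r-r'|^2}$. Sorting the bijections according to the starting box assigned to each final point, we get
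\[
\sum_\sigma\int\prod_ihe^{c_1D_i^2}d\BB\le C^n\prod_\Delta n_\Delta!\ .
\]
A leg that starts in $\Delta$ and visits $S$ has $d(\Delta,S)\le D+C$ and $g(m)^{-1}g(m')^{-1}\le Cg_0^{-2k}e^{CD}$. Combining these bounds with (\ref{crowd}), $U\ge\sum U_\Delta$ and $n_\Delta!K^{-n_\Delta}\le t_\Delta^{n_\Delta}$, we find
\[
\cK''\le\prod_\Delta\Big[\Theta\,e^{-c\,t_\Delta^{2/5}-c\,d(\Delta,S)^2}\Big]^{Kt_\Delta},
\qquad\Theta=Ce^{8\kappa_0}g_0^{-2k}.
\]
A factor exceeds one only if $d(\Delta,S)^2\le C\log\Theta$ and $t_\Delta\le C(\log\Theta)^{5/2}$. Hence $\cK''\le\exp\{CK(\log\Theta)^5|S|\}$, and
\begin{equation}\label{PQb}
\EE F(\omega_S)\le e^{(CK(\log\Theta)^5+Cg_0b)|S|}\big(\EE_\QQ F(\omega_S)^2\big)^{1/2}.
\end{equation}

It remains to bound $b$. Let $S'$ be $S$ together with its neighbours, and let $e_S$ be the number of exceptional boxes in $S$. Then $N_S\le k|\omega_{S'}|+C_\eps e_S$. Lemma \ref{exc} gives $\EE e^{2C_\eps e_S}\le2^{|S|}$ for large $u$. Applying (\ref{PQb}) to $e^{2k|\omega_{S'}|}$ and using the Cauchy--Schwarz inequality, we obtain
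\[
b\le CK(\log\Theta)^5+Cg_0b .
\]
Choose $g_0$ so that $Cg_0\le1/2$. Then $b\le C\kappa_0^5K$, and (\ref{PQb}) and (\ref{b}) give the lemma.
\end{proof}

\section{Absence of Lower-Order Condensation}\label{S3}

{\bf Proof of Theorem \ref{decay}.} All kernels are non-negative, so we may take $f,f'\ge0$. By (\ref{FK}), $\Tr[a^*(f')a(f)\cT^p]$ is an integral over $p$ consecutive sets of legs $\omega^1,\dots,\omega^p$. They satisfy $\omega^i(\tau)=\omega^{i+1}(0)$ for $i<p$, and
\[
\omega^p(\tau)=X\cup Y,\qquad\omega^1(0)=X\cup Y',
\]
with the weight $f(Y)f'(Y')$.

For $i\in\ZZ/p\ZZ$, mark the pair $(\Delta,i)$ if $\Delta$ is exceptional for $\omega^i$. Mark also the $2j$ \emph{sources} $(\Delta_l,1)$ and $(\Delta'_l,1)$. Link two marked pairs if their boxes are within distance $2$ and their indices within distance $1$. Let $\cC$ be the linked cluster of the source $(\Delta_1,1)$. Let $A_i$ be the set of exceptional legs of $\omega^i$ that visit a box $\Delta$ with $(\Delta,i)\in\cC$. It is a union of components, and it visits exactly the exceptional boxes of $\cC$ with index $i$.

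We claim that $\cC$ contains a source $(\Delta'_l,1)$. Suppose that it does not. Let $\Lambda_i$ be the union of the boxes within distance $1$ of a box of $\cC$ with index $i$ or $i+1$. The exceptional legs of $\omega^i$ ending in $\Lambda_i$ are precisely those of $A_i$. The exceptional legs of $\omega^{i+1}$ starting in $\Lambda_i$ are precisely those of $A_{i+1}$.

The boxes next to the boundary of $\Lambda_i$ are unmarked at both indices. So the particles near this boundary belong to perfect components on both sides of the time interface. They form the same molecules on both sides, since these are determined by the $2\delta$-bonds at the interface. Counting the particles in $\Lambda_i$ modulo $k$ on the two sides gives
\[
|A_i|\equiv|A_{i+1}|\quad(i<p),\qquad|A_p|\equiv|A_1|+|Y\cap\Lambda_p| .
\]
We have used $Y'\cap\Lambda_p=\emptyset$. Since $1\le|Y\cap\Lambda_p|\le j<k$, this is a contradiction.

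The same argument applies to every source. Starting from one that realizes the Hausdorff distance, we find a cluster with $n\ge d/2-2j$ exceptional pairs. There are at most $C^{n+1}$ possibilities for these pairs. Fix one, and let $S_i$ be its boxes with index $i$. Apply Lemma \ref{remove} in each layer with $g=1_{S_i}$, and then H\"older's inequality to the $p$ factors in the trace. By Lemma \ref{exc} the contribution is at most
\[
C_\eps\|f\|\,\|f'\|\prod_i\big(C_\eps^{|S_i|}\|\cK_{S_i}\|_2\,Z^{1/p}\big)
\le C_\eps\|f\|\,\|f'\|\,Z\,(C_\eps e^{-\lambda})^n .
\]
Taking $\lambda$ large and summing proves the theorem. \hfill$\square$

\section{The Molecular Condensate}\label{S4}

We use three further parameters: an odd integer $\ell$, a number $M$, and a set $\cS_0$ equal to $\eps$ times a fixed compact subset of $\cS$. They are chosen in Lemma \ref{safe}, after $\kappa_0$ and before $K$. Constants $C_0$ may depend on $\kappa_0$, $\ell$ and $M$, but not on $K$, $\eps$ or $u$. Put $R=4\ell$.

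A \emph{cell} is a cube of $\ell^3$ boxes. We use a block of cells indexed by
\[
Q=\{z\in\ZZ^3:|z|\le L/8\ell\}.
\]
Let $x^+$ be the union of the cell $x$ and its $26$ neighbours, and put
\[
f_x(m)=\psi(s)\,1(r\in x^+),\qquad Z_{xy}=\Tr[\cT^{p-1}a^*(f_y)\,\cT a(f_x)] .
\]
Transposition shows that $Z_{xy}=Z_{yx}$. We shall prove that $Z_{xy}Z_{yx}\ge cZ^2$.

We first reduce the problem to matchings. Two sets of legs \emph{touch} if a leg of one is within $\eps$ of a leg of the other at some time. A pair $(m,m')$ is \emph{admissible} if $s,s'\in\cS_0$ and $|r-r'|\le R$. A perfect component is \emph{mobile} if its ends are admissible, $D\le2R$, and it touches no other leg. By (\ref{ell}) and (\ref{gap}), for small $\eps$ the restriction of $\mathfrak l$ to admissible ends and $D\le2R$ is
\[
\psi(s)\psi(s')\,t(m,m')\,dm\,dm'\,\BB'_{mm'},\qquad C_0^{-1}\le t\le C_0,
\]
where $\BB'$ is $\BB$ conditioned on $D\le2R$.

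We enlarge the probability space as follows. For every admissible pair formed by the initial point of one perfect component and the final point of another, we sample an independent molecular leg with law $\BB'$. We call it a \emph{ghost}.

Let $P$ and $P'$ be the sets of initial and final points of the mobile components, and let $\omega^{\rm f}$ be the remaining legs of $\omega$. The mobile components and the ghosts provide one leg $\omega_{mm'}$ for each admissible pair in $P\times P'$. The \emph{environment} $\xi$ consists of $\omega^{\rm f}$, $P$, $P'$ and this table of legs. The remaining information is the bijection $\sigma:P\to P'$ which says which legs are real. Put
\[
d\xi=w(\omega^{\rm f})\,\cT^{p-1}\big(\omega^{\rm f}(0)\cup P,\,\omega^{\rm f}(\tau)\cup P'\big)
\prod_{P}\psi\prod_{P'}\psi\;d\omega^{\rm f}\,dP\,dP'\prod d\BB'_{mm'} ,
\]
restricted to shapes in $\cS_0$ and to sets $\omega^{\rm f}$ with no mobile component. Define
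\[
\sw(\sigma)=e^{-U(\sigma)}\prod_{m\in P}t(m,\sigma m),
\]
where $U(\sigma)$ is the part of the integrated $W$-energy that involves the legs $\omega_{m,\sigma m}$. We set $\sw(\sigma)=0$ unless all pairs $(m,\sigma m)$ are admissible and their legs touch neither each other nor $\omega^{\rm f}$. Let $\sw(\sigma,m_0)$ be defined in the same way, but with the pair $(m_0,\sigma m_0)$ left out.

A set of legs splits uniquely into its mobile part and the rest. Therefore $(\xi,\sigma)$ has the law $Z^{-1}\sw(\sigma)\,d\xi$. The two molecules supplied by $a(f_x)$ and $a^*(f_y)$ can be included in $P$ and $P'$, so the same decomposition gives
\begin{equation}\label{Zxy}
Z_{xy}\ge\int d\xi\sum_{\sigma}\ \sum_{m_0\in x^+,\ \sigma m_0\in y^+}\sw(\sigma,m_0).
\end{equation}

A cell $z$ is \emph{clean} if it has the following two properties, which depend on $\xi$ only.
\begin{itemize}
\item[(C1)] At most $kMK$ legs of $\omega^{\rm f}$ and at most $MK$ points of $P$ come within $6R$ of $z$.
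\item[(C2)] No $\omega_{mm'}$ with $m\in z$ touches $\omega^{\rm f}$, or touches an $\omega_{nn'}$ with $n\ne m$ and $n'\ne m'$.
\end{itemize}
A point $m\in P$ is \emph{short} for $\sigma$ if the centres of $m$ and $\sigma m$ are within distance $\ell$. A clean cell is \emph{open} for $\sigma$ if it contains at least $K/4$ short points. It is \emph{safe} if it contains at least $K/2$.

\begin{lemma}\label{safe}
For large $\kappa_0$ one can choose $\ell$, $M$ and $\cS_0$ with the following property. Given $\eta>0$, the unsafe cells are $\eta$-sparse if $K$, $1/\eps$ and $u$ are successively chosen large.
\end{lemma}

Fix distinct cells $x,y$. Lemma \ref{guide} provides a random nearest-neighbour path $\gamma$ from $x$ to $y$, the \emph{guide}, which we take independent of $(\xi,\sigma)$. Two independent guides satisfy
\begin{equation}\label{EIT}
\EE\,e^{c_*I(\gamma,\tilde\gamma)}\le C,\qquad
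I(\gamma,\tilde\gamma)=\sum_{z\in\gamma,\ \tilde z\in\tilde\gamma}e^{-|z-\tilde z|}.
\end{equation}
We assume $|x|,|y|\le cL/\ell$, with $c$ so small that the guides stay in the central half of $Q$.

Consider the $*$-connected clusters of non-open cells of $Q$ that meet $\gamma$. The \emph{route} is the first, in some fixed order, of the self-avoiding nearest-neighbour paths from $x$ to $y$ in $Q$ that use only open cells lying on $\gamma$ or next to these clusters. If a route exists, we choose a short point uniformly in each of its cells. This gives a sequence $\pi=(m_0,\dots,m_l)$ with $m_0\in x$ and $m_l\in y$. Let $\Pi(\pi|\sigma)$ be its probability, averaged over $\gamma$.

Let $c_\pi$ be the cycle $m_i\mapsto m_{i-1}$, $m_0\mapsto m_l$, and put $\sigma_+=\sigma c_\pi$. The new pairs $(m_i,\sigma m_{i-1})$ are admissible and start in clean cells. So $\sw(\sigma)>0$ implies $\sw(\sigma_+,m_0)>0$. Moreover $\sigma_+m_0\in y^+$, so $(\sigma_+,m_0)$ occurs in (\ref{Zxy}).

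Link two unsafe cells if they are within distance $100$, and call the resulting classes \emph{islands}. An island is \emph{shared} if it is within distance $100$ of both $\gamma$ and $\tilde\gamma$. Put
\[
\Xi(\xi,\sigma)=\EE_{\gamma,\tilde\gamma}\Big[e^{c_*I(\gamma,\tilde\gamma)/2}\prod_{B\text{ shared}}5^{|B|}\Big].
\]

\begin{lemma}\label{route}
If the unsafe cells are $\eta$-sparse for a small absolute constant $\eta$, and $L$ is large, then $\EE\,\Xi\le C$ and a route exists with probability at least $3/4$.
\end{lemma}

For a number $\Xi_0$ define
\[
\nu(\sigma_+,m_0)=\sum\sw(\sigma)\,\Pi(\pi|\sigma).
\]
The sum is over those $\sigma$ with $\Xi(\xi,\sigma)\le\Xi_0$ and those $\pi$ starting at $m_0$ for which $\sigma c_\pi=\sigma_+$.

\begin{lemma}\label{second}
If $K$ is large, depending on $\kappa_0$, $\ell$ and $M$, then
\[
\int d\xi\sum_{\sigma_+,m_0}\frac{\nu(\sigma_+,m_0)^2}{\sw(\sigma_+,m_0)}\le\Xi_0\,Z_{yx}.
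\]
\end{lemma}

We first derive the theorems from these three lemmas.

\medskip\noindent
{\bf Proof of Theorem \ref{odlro}.} Take $\Xi_0=4\,\EE\,\Xi\le C$. By Lemmas \ref{safe} and \ref{route} and Markov's inequality, $\int d\xi\sum\nu\ge Z/2$. The Cauchy--Schwarz inequality, (\ref{Zxy}) and Lemma \ref{second} give
\[
Z^2/4\le\Xi_0\,Z_{xy}Z_{yx}=\Xi_0\,Z_{xy}^2 .
\]
This holds for at least $c\,\ell^{-6}V^2$ pairs $(x,y)$. Since $\sum_xf_x\le27\,V^{1/2}\chi$ and all kernels are non-negative, summation proves the theorem. \hfill$\square$

\medskip\noindent
{\bf Proof of Theorem \ref{main}.} The first bound in (\ref{result}) follows from (\ref{super}) by Jensen's inequality. The third follows from Theorem \ref{decay} by the Schur test, because the sum of $e^{-d}$ over either family of boxes is bounded.

For the second, write $V^{1/2}\chi$ as a sum over boxes. This gives $\|a(\chi)\|^2\le C_\eps V$. By Theorem \ref{odlro} and (\ref{logc}), with the constant $c$ of that theorem,
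\[
c\le\big(V^{-1}\la a^*(\chi)a(\chi)\ra\big)^{1-1/p}\,C_\eps^{1/p}.
\]
As $1/p\le1/2$, the lower bound follows uniformly in $\beta$. \hfill$\square$

\medskip
We now prove the lemmas.

\medskip\noindent
{\bf Proof of Lemma \ref{safe}.} Let $z^\circ$ be the central box of the cell $z$. Let $z^\bullet$ be the union of the boxes within distance $R_0+3$ of $z^\circ$, and $\hat z$ the union of those within $10R$ of $z$. A molecular leg is \emph{fit} if $D\le\ell/4$ and both its end shapes are in $\cS_0$.

A \emph{trial leg} in $z$ is sampled from $\psi(s)\psi(s')\,\mathfrak l$, restricted to centres of mass staying in $z^\circ$ and then normalized. Since $\iint\psi q\psi=1$, the mass before normalization is at least $ce^{\kappa_0}$. We call $z$ \emph{obstructed} if, given $\omega$, $K$ independent trial legs touch each other or a perfect component with probability greater than $1/2$.

Consider the following events.
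\begin{itemize}
\item[(a)] An exceptional leg visits $\hat z$.
\item[(b)] More than $MK$ perfect components visit $\hat z$.
\item[(c)] More than $K/2$ unfit perfect components visit $z^\bullet$.
\item[(d)] The cell $z$ is obstructed, or two legs with different initial points and different final points touch, each being a perfect component visiting $\hat z$ or a ghost between the ends of two such components.
\item[(e)] At most $K$ perfect components visit $z^\bullet$, no exceptional leg does, and $z$ is not obstructed.
\end{itemize}
Suppose that none of them occurs. Then $z$ is clean, and at least $K/2$ fit components visit $z^\bullet$. For large $\ell$ these start in $z$, and they are mobile and short. So $z$ is safe. It thus suffices to show that each event defines an arbitrarily sparse set of cells. For (a) this follows from Lemma \ref{exc}. Below, $\cZ$ is a fixed set of cells.

\emph{Event (e).} We insert $K$ molecules in each cell of $\cZ$. Let $\Phi(X)=\prod\psi(s)$ if $X$ consists of $K$ molecules centred in each $z^\circ$, $z\in\cZ$, at mutual distances greater than $\eps$. Put $\Phi=0$ otherwise. Then $\|\Phi\|^2\le K!^{-|\cZ|}$.

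In the path integral for $\Tr[\cT^{p-1}a(\Phi)\cT a^*(\Phi)]$, keep only the terms in which the created particles are the annihilated ones, and travel as trial legs touching nothing. On (e), their $W$-energy is at most $CK$ per cell. Hence
\[
Z^{-1}\Tr[\cT^{p-1}a(\Phi)\cT a^*(\Phi)]\ge
\PP(\text{(e) on }\cZ)\Big[\frac{(ce^{\kappa_0})^K}{K!}\Big]^{|\cZ|}.
\]
For an upper bound let $g=\kappa_0^{-5}$ on $\bigcup_{\cZ}z^\bullet$ and $g=0$ elsewhere. The Cauchy--Schwarz inequality with the weight $g(X)$ gives
\[
a^*(\Phi)a(\Phi)\le\|\Phi/\sqrt g\|^2\,G,\qquad
a(\Phi)a^*(\Phi)\le\|\Phi\sqrt{G/g}\|^2\,G .
\]
For the second inequality we used $\sum_{X'\subset X}g(X')=G(X)$. Both prefactors are at most $K!^{-|\cZ|}(2\kappa_0^5)^{kK|\cZ|}$, and $\la G\ra\le e^{CK|\cZ|}$ by (\ref{super}). Using (\ref{logc}) we conclude that
\[
\PP(\text{(e) on }\cZ)\le(C\kappa_0^{5k}e^{-\kappa_0})^{K|\cZ|}\le e^{-K|\cZ|}
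\]
for large $\kappa_0$. This fixes $\kappa_0$, independently of $\ell$.

\emph{Event (c).} A leg visits at most $C\sn$ of the sets $z^\bullet$. The exponential Markov inequality for the Poisson process gives
\[
\QQ(\text{(c) on }\cZ)\le\exp\Big\{K|\cZ|\Big(-\frac\lambda2+
C\,\EE\big[\sn\,e^{C\lambda\sn};\ \text{unfit}\big]\Big)\Big\},
\]
where the expectation is over a single leg of $\QQ$. Take $\lambda$ to be a large multiple of $\kappa_0^5$. Then choose $\ell$ and $\cS_0$ so large that the second term in the bracket is at most one, which is possible by (\ref{gap}). Applying (\ref{PQ}) to $S=\bigcup z^\bullet$ shows that (c) is $e^{-K}$-sparse.

\emph{Event (b).} In the same way $\QQ(\text{(b) on }\cZ)\le e^{(C_\ell-M)K|\cZ|}$, where $C_\ell$ depends on $\ell$ but not on $M$. Applying (\ref{PQ}) to $S=\bigcup\hat z$ shows that (b) is $e^{-K}$-sparse for large $M$.

\emph{Event (d).} Now $K$ is fixed. Apply (\ref{PQ}) with $S=\bigcup\hat z$ to the conditional probability of the event given the perfect components. We see that it suffices to make (d) arbitrarily sparse under $\QQ$. By the exponential Markov inequality again, the cells for which $\hat z$ is visited by a leg with $D>R'$ are arbitrarily sparse when $R'$ is large.

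After deleting those legs, the events (d) are independent for cells far apart, with a range of dependence that does not involve $\eps$. So it suffices that the probability for one cell tends to zero with $\eps$. The numbers of legs, ghosts and trial legs involved have bounded moments. The probability that two distinct initial points, or two distinct final points, are within $\sqrt\eps$ is $O(\eps^{3/2})$.

Outside that event, the difference of two centres of mass is dominated, up to a constant factor, by a Brownian bridge whose ends are at least $\sqrt\eps$ from the origin. Each half of such a bridge has bounded density with respect to Brownian motion. It therefore reaches the ball of radius $2\eps$ with probability $O(\sqrt\eps)$. A union bound, together with Markov's inequality for obstruction, completes the proof. \hfill$\square$

\medskip\noindent
{\bf Proof of Lemma \ref{route}.} Summing over the possible families of shared islands, for fixed guides, we get
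\[
\EE\prod_{B\text{ shared}}5^{|B|}\le\exp\sum_B(5\eta)^{|B|}\le e^{C\eta I(\gamma,\tilde\gamma)} .
\]
The sum runs over the linked sets within distance $100$ of both guides. We used that at most $C^n$ linked sets of size $n$ lie near a given cell, and that a set near both $z$ and $\tilde z$ has at least $|z-\tilde z|/100-1$ cells. For small $\eta$, (\ref{EIT}) gives $\EE\,\Xi\le C$.

A $*$-connected set of $n$ cells that contains $x$, or separates it from infinity, lies within distance $n$ of $x$. So with probability at least $1-C\eta$ no cluster of non-open cells contains or encloses $x$ or $y$. The probability that a cluster joins $\gamma$ to the boundary of $Q$ is at most $CL(C\eta)^{cL/\ell}$. Assume that neither happens.

We use Kesten's lemma \cite{Ke}, \cite[Theorem 4]{Ti}. It states that if $\cC\subset\ZZ^3$ is finite and $*$-connected, then the sites outside $\cC$ that are $*$-adjacent to it, and are joined to infinity by a nearest-neighbour path avoiding it, form a nearest-neighbour connected set.

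Follow $\gamma$ until it is about to enter a cluster. Move along this boundary, which consists of open cells, to the cell following the last visit of $\gamma$ to the cluster. Both ends of this detour belong to the boundary, since they are joined to $x$ and $y$ respectively by paths avoiding the cluster. Continuing in this way and erasing loops produces a route. \hfill$\square$

\medskip\noindent
{\bf Proof of Lemma \ref{second}.} Fix $\xi$. Expanding the square gives the sum of
\begin{equation}\label{term}
\frac{\sw(\sigma)\,\sw(\tilde\sigma)}{\sw(\sigma_+,m_0)}\,\Pi(\pi|\sigma)\,\Pi(\tilde\pi|\tilde\sigma)
\end{equation}
over $\sigma$, $\pi=(m_0,\dots,m_l)$ and $\tilde\pi=(n_0,\dots,n_{\tilde l})$ with $n_0=m_0$. Here $\tilde\sigma$ is determined by $\tilde\sigma c_{\tilde\pi}=\sigma c_\pi=\sigma_+$. We consider only non-zero terms.

\emph{Step 1: comparison of weights.} Put $\sigma_-=\sigma c_{\tilde\pi}^{-1}$, and let $n_{\tilde l+1}=n_0$. Outside $\tilde\pi$ we have $\sigma_-=\sigma$ and $\tilde\sigma=\sigma_+$. On $\tilde\pi$ we have $\sigma_-n_i=\sigma n_{i+1}$ and $\tilde\sigma n_i=\sigma_+n_{i+1}$. Since $\sigma_+=\sigma$ outside $\pi$,
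\begin{equation}\label{agree}
\sigma_-n_i=\tilde\sigma n_i\qquad\text{unless }n_{i+1}\in\pi .
\end{equation}
For $i<\tilde l$, the point $\sigma_-n_i$ is thus within $\ell$ of $n_i$ or of $n_{i+1}$. So the new pairs of $\sigma_-$ are admissible, and $\sw(\sigma_-,n_{\tilde l})>0$ by (C2). Also $n_{\tilde l}\in y$ and $\sigma_-n_{\tilde l}=\sigma m_0\in x^+$. Hence $(\sigma_-,n_{\tilde l})$ occurs in the lower bound (\ref{Zxy}) for $Z_{yx}$.

Let $[\sigma]$ be the counting measure on the pairs used by $\sigma$. In $[\sigma_+]$ and $[\sigma_-]$ we leave out the pairs starting at $m_0$ and $n_{\tilde l}$ respectively. For all four states,
\[
\log\sw=\big(\mathcal L,[\,\cdot\,]\big)-\tfrac12\big([\,\cdot\,],\mathcal I[\,\cdot\,]\big).
\]
Here $\mathcal I$ is the $W$-interaction between two legs of the table. It is at most $C/K$, and vanishes unless they start within $5R$ of each other. The linear term $\mathcal L$ contains $\log t$, the self-energy correction and the interaction with $\omega^{\rm f}$. By (C1), $|\mathcal L|\le C_0$ and $\mathcal I[\tilde\sigma]\le C_0$ on admissible pairs starting in clean cells. Put
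\[
\alpha=[\sigma_+]-[\sigma],\qquad\tilde\alpha=[\sigma_-]-[\sigma],\qquad
\zeta=[\sigma]+[\tilde\sigma]-[\sigma_+]-[\sigma_-].
\]
By (\ref{agree}), $\zeta$ is carried by pairs starting at those $n_i$ for which $n_i\in\pi$ or $n_{i+1}\in\pi$. Its total variation is at most $8|\pi\cap\tilde\pi|$, and at most $4$ per cell. The measures $\alpha$ and $\tilde\alpha$ have variation at most $2$ in each cell of their respective routes, and vanish elsewhere. Consequently
\begin{align}
\log\frac{\sw(\sigma)\,\sw(\tilde\sigma)}{\sw(\sigma_+,m_0)\,\sw(\sigma_-,n_{\tilde l})}
&=(\mathcal L,\zeta)-(\alpha,\mathcal I\tilde\alpha)-\big(\zeta,\mathcal I([\tilde\sigma]-\zeta/2)\big)\notag\\
&\le C_0|\pi\cap\tilde\pi|+\frac CK\,o(\pi,\tilde\pi),\label{ratio}
\end{align}
where $o(\pi,\tilde\pi)$ is the number of cells on the first route within distance $21$ of the second.

\emph{Step 2: counting the routes.} We now sum (\ref{term}) with $(\sigma_-,n_{\tilde l})$ fixed. The sequences $\pi$ and $\tilde\pi$ determine $\sigma$ and $\tilde\sigma$. By (\ref{ratio}) and (\ref{Zxy}) it suffices to prove that
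\begin{equation}\label{goal}
\sum_{\pi,\tilde\pi}\Pi(\pi|\sigma)\,\Pi(\tilde\pi|\tilde\sigma)\,
e^{C_0|\pi\cap\tilde\pi|+Co(\pi,\tilde\pi)/K}\le\Xi_0 .
\end{equation}
Let $\sigma_*$ be the value of $\sigma$ in any one term, so that $\Xi(\xi,\sigma_*)\le\Xi_0$. Safe cells and islands will refer to $\sigma_*$. Every $\sigma$ and $\tilde\sigma$ in the sum differs from $\sigma_*$, and from $\sigma_-$, at no more than four points per cell. For $K\ge16$, safe cells are therefore open for all of them.

Fix the two guides. Let $\mathcal N$ be the union of $\gamma$ and the islands within distance $100$ of it, and define $\tilde{\mathcal N}$ from $\tilde\gamma$ likewise. The route of $\sigma$ stays within distance $1$ of $\mathcal N$. It is determined by which unsafe cells of $\mathcal N$ are open for $\sigma$. The same holds for $\tilde\sigma$ and $\tilde{\mathcal N}$. Let $\cO$ be the set of cells within distance $50$ of both $\mathcal N$ and $\tilde{\mathcal N}$. Then $o(\pi,\tilde\pi)\le|\cO|$.

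The bijection $\sigma$ differs from $\sigma_-$ only on $\tilde\pi$. By (\ref{agree}), $\tilde\sigma$ differs from $\sigma_-$ only in cells on or next to the route of $\pi$. So outside $\cO$, $\sigma$ agrees with $\sigma_-$ within distance $1$ of $\mathcal N$, and $\tilde\sigma$ agrees with $\sigma_-$ within distance $1$ of $\tilde{\mathcal N}$. If $\cO$ contains $n_*$ unsafe cells, at most $4^{n_*}$ pairs of routes can therefore occur.

\emph{Step 3: summing over the points.} Fix both routes, and the set $\mathcal X\subset\cO$ of cells in which $\pi$ and $\tilde\pi$ use the same point. The choice in a cell of $\mathcal X$ contributes at most $MK(4/K)^2$ to the sum of the probabilities. The choice of $n_i$ when the cell of $n_{i+1}$ is in $\mathcal X$ contributes at most $MK\cdot4/K$.

Every other chosen point is short for $\sigma_-$, by (\ref{agree}) and because $\sigma=\sigma_-$ outside $\tilde\pi$. If its cell contains $n$ points short for $\sigma_-$, its probability is $1/n$ outside $\cO$ and at most $(1+16/K)/n$ in $\cO$. Including the exponential in (\ref{goal}), the sum for fixed routes is thus at most
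\[
e^{C|\cO|/K}\sum_{\mathcal X\subset\cO}(C_0/K)^{|\mathcal X|}\le e^{C_0|\cO|/K}.
\]

Finally, a cell of $\cO$ is within distance $50$ either of both guides or of a shared island. An unsafe cell of $\cO$ belongs to a shared island. Hence
\[
4^{n_*}e^{C_0|\cO|/K}\le e^{C_0I(\gamma,\tilde\gamma)/K}\prod_{B\text{ shared}}\big(4e^{C_0/K}\big)^{|B|}.
\]
For large $K$ the average of this expression over the guides is at most $\Xi(\xi,\sigma_*)$. This proves (\ref{goal}) and the lemma. \hfill$\square$

\section{Discussion}\label{S5}

(a) Let $k=2$. In terms of the plane-wave operators $a_{\mathbf p}$, the operator $V^{1/2}a(\chi)$ is a constant multiple of
\[
Q_\Lambda=\sum_{\mathbf p}\lambda(\mathbf p)\,a_{\mathbf p}a_{-\mathbf p},
\]
where $\lambda$ is the Fourier transform of the pair wave function. This is the pair operator of the PBH. Theorem \ref{main} says that
\[
\liminf_{L\to\infty}V^{-2}\la Q_\Lambda^*Q_\Lambda\ra>0,\qquad
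\sup_{L\ge L_0}\ \sup_{\mathbf p}\ \la a_{\mathbf p}^*a_{\mathbf p}\ra<\infty .
\]
The second bound excludes generalized condensation as well, since the modes with $|\mathbf p|\le p_0$ carry a density $O(p_0^3)$. In the notation of \cite{PZ2} we have $\bar q\ne0$ and $m_0=0$. The intermediate phase of the PBH is therefore not an artefact of the truncation. No symmetry-breaking source is needed to see it.

(b) Keep the hard cores of the pair potential in Appendix A and set the depth of the well to zero. Theorem \ref{main} then applies with $k=1$ and $\mu=\kappa$, and we may use the same $\kappa_0$, $K$ and $\eps$ in both cases. It gives an ordinary condensate. So, at any fixed $\beta\ge2$, the one-particle condensate density is positive at $u=0$ and vanishes on an open set of $(u,\mu)$ where pairs condense. It cannot be analytic along a path from the first regime into the second. This confirms, for this family, the conclusion of \cite{NSJ} that the two condensates are distinct phases.

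(c) Our pair potential is not central, and there is a reason for this. Bruch and Sawada \cite{BS} gave conditions under which the two- and three-boson ground-state energies of a central potential satisfy $E_3\le3E_2$. Bound triples then have lower energy per particle than pairs. In our central example the condensing objects are tetrahedra. That gas has ODLRO in $\gamma^{(4)}$, while $\gamma^{(1)}$, $\gamma^{(2)}$ and $\gamma^{(3)}$ are bounded.

(d) Theorem \ref{main} is a strong-binding result: $u$ is chosen after $K$ and $\eps$, and we have not optimized any constant. We do not treat the dilute limit with a fixed well, and we do not remove the weak repulsion $W$. Nor do we obtain both stages of condensation for one and the same potential as the temperature or the density varies. These questions remain open.

\appendix
\section*{Appendix A: Examples}
\setcounter{section}{1}\setcounter{equation}{0}\setcounter{lemma}{0}

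\emph{Pairs.} Let $|e|=3/8$. Put $\phi=+\infty$ on the closed balls of radius $1/8$ about $0$ and $\pm2e$. Put $\phi=-1$ on the open balls of radius $1/32$ about $\pm e$, and $\phi=0$ elsewhere.

Let $\delta\le1/64$. If a point has two $\delta$-bonds, the difference of its two partners is within $6/64$ of $0$ or $\pm2e$, where $\phi_\delta=+\infty$. Otherwise $\cE_\delta$ is at least half the number of unbonded points. So (A) holds with $k=2$. The space $\cS$ is a ball, so (B) holds too.

\medskip
The other examples rest on the following lemma.

\begin{lemma}
Let $\Omega\subset\{r_0<|x|<1/3\}$. Put $\phi=+\infty$ for $|x|\le r_0$, $\phi=-1$ on $\Omega$, $\phi=h_0$ on the rest of $\{|x|<1\}$, and $\phi=0$ for $|x|\ge1$. Suppose that for some $0<\delta_0<\min(r_0/2,1/9)$ no $k+1$ points are pairwise $\delta_0$-bonded. Then {\rm(A)} holds for large $h_0$.
\end{lemma}

\begin{proof}
Assume $\cE_\delta(X)<\infty$. By the hard core, each point has at most $n_0$ bonds, where $n_0$ depends only on $r_0$. Call a point frustrated if two of its partners are not bonded to each other. These two are less than $1-\delta$ apart, so they have energy at least $h_0$. Such a pair frustrates at most $n_0$ points. Thus
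\[
\cE_\delta(X)\ge\frac12\sum_{x\in X}(k-1-\deg x)+\frac{h_0}{n_0}\,\#\{\text{frustrated points}\}.
\]
An unfrustrated point has degree at most $k-1$. For $h_0\ge n_0^2$, the right-hand side is therefore at least half the number of points that are frustrated or have degree less than $k-1$. If neither a point nor any of its partners is of this kind, they form a $\delta$-molecule. So (A) holds with $c_0=1/(2n_0+2)$.
\end{proof}

\emph{A central potential.} Take $r_0=1/4$ and $\Omega=\{r_0<|x|<r_0+\eta\}$. There are no five equidistant points in $\RR^3$. By compactness the lemma applies with $k=4$ for small $\eta$ and $\delta_0$. For small $\eta$, any six lengths in $(r_0,r_0+\eta)$ are the edges of a non-degenerate tetrahedron. Every shape can thus be deformed within $\cS$ into a regular tetrahedron of edge $r_0+\eta/2$. These differ, as unordered sets, by rotations. Hence (B) holds.

\medskip
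\emph{Arbitrary $k\ge2$.} Take $|e|=1/(3k)$, $r_0=|e|/2$ and $\delta_0=|e|/10$. Let $\Omega$ be the union of the open balls of radius $|e|/10$ about $je$, $0<|j|<k$. For pairwise $\delta_0$-bonded points the integers $j$ attached to the differences are additive. The points are therefore labelled by distinct integers differing by less than $k$, and there are at most $k$ of them. The space $\cS$ is described by the convex conditions $|x_i-x_j-(i-j)e|<|e|/10$. So (A) and (B) hold.

\section*{Appendix B: Random Guides}
\setcounter{section}{2}\setcounter{equation}{0}\setcounter{lemma}{0}

The following construction is a variant of those in \cite{BPP,HM,AMMSS}.

\begin{lemma}\label{guide}
For distinct $x,y\in\ZZ^3$ there is a random nearest-neighbour path from $x$ to $y$, with at most $C|x-y|$ steps, which satisfies (\ref{EIT}) with absolute constants $c_*,C>0$.
\end{lemma}

\begin{proof}
By symmetry we may assume that the first coordinate of $y-x$ is $n=|y-x|$. For $j\ge0$ and $t'\in2^j\ZZ$ with $[t'-2^j,t'+2^j]\subset[0,n]$, let $\theta_{j,t'}$ be independent and uniform on $\{0\}\times[-1,1]^2$. Put
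\[
\Gamma(t)=x+\frac tn(y-x)+\sum_{j,t'}2^{3j/4}\big(1-2^{-j}|t-t'|\big)_+\,\theta_{j,t'} .
\]
This curve joins $x$ to $y$, and it is uniformly Lipschitz because $\sum2^{-j/4}<\infty$. Round $\Gamma(0),\dots,\Gamma(n)$ to lattice points and join them by shortest paths to obtain $\gamma$. The first coordinate of $\Gamma$ has unit speed, so two copies satisfy
\[
I(\gamma,\tilde\gamma)\le C\sum_{t=0}^nV_t,\qquad V_t=e^{-c|\Gamma(t)-\tilde\Gamma(t)|}.
\]

Fix $\tilde\Gamma$ and integers $0\le t_1<\dots<t_l\le n$. Put $t_0=0$ and $d_i=\min(t_i-t_{i-1},\,n-t_i)$. If $d_i\ge2$, choose $j$ with $d_i/4<2^j\le d_i/2$, and the point $t'\in2^j\ZZ$ nearest to $t_i$. The corresponding tent function is at least $1/2$ at $t_i$ and vanishes at $t_1,\dots,t_{i-1}$. Integrating $V_{t_i}$ over $\theta_{j,t'}$ gives at most $C2^{-3j/2}$. Doing this for $i=l,l-1,\dots,1$, we get
\[
\EE\prod_{i=1}^lV_{t_i}\le\prod_{i=1}^lC(1+d_i)^{-3/2}.
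\]
The sum of the right-hand side over $t_1<\dots<t_l$ is at most $C^l$. For small $c_*$ it follows that
\[
\EE\,e^{c_*I}\le\EE\prod_t(1+Cc_*V_t)\le\sum_{l\ge0}(Cc_*)^l\le2 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{VB} J.~G. Valatin and D. Butler, On the collective properties of a boson system, \emph{Nuovo Cimento} {\bf10} (1958) 37.

\bibitem{ZT} D.~N. Zubarev and Yu.~A. Tserkovnikov, \emph{Dokl. Akad. Nauk SSSR} {\bf120} (1958) 991.

\bibitem{IMV} G. Iadonisi, M. Marinaro and R. Vasudevan, Possibility of two stages of phase transition in an interacting Bose gas, \emph{Nuovo Cimento B} {\bf70} (1982) 147.

\bibitem{PZ1} J.~V. Pul\'e and V.~A. Zagrebnov, A pair Hamiltonian model of a non-ideal boson gas, \emph{Ann. Inst. H. Poincar\'e} {\bf59} (1993) 421.

\bibitem{PZ2} J.~V. Pul\'e and V.~A. Zagrebnov, Proof of the variational principle for a pair Hamiltonian boson model, \emph{Rev. Math. Phys.} {\bf19} (2007) 157.

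\bibitem{NSJ} P. Nozi\`eres and D. Saint James, Particle vs.\ pair condensation in attractive Bose liquids, \emph{J. Physique} {\bf43} (1982) 1133.

\bibitem{RPW} L. Radzihovsky, J. Park and P.~B. Weichman, Superfluid transitions in bosonic atom-molecule mixtures near a Feshbach resonance, \emph{Phys. Rev. Lett.} {\bf92} (2004) 160402.

\bibitem{RDSS} M.~W.~J. Romans, R.~A. Duine, S. Sachdev and H.~T.~C. Stoof, Quantum phase transition in an atomic Bose gas with a Feshbach resonance, \emph{Phys. Rev. Lett.} {\bf93} (2004) 020405.

\bibitem{Ya} C.~N. Yang, Concept of off-diagonal long-range order and the quantum phases of liquid He and of superconductors, \emph{Rev. Mod. Phys.} {\bf34} (1962) 694.

\bibitem{BKM} R. Bendjama, B. Kumar and F. Mila, Absence of single particle Bose--Einstein condensation at low densities for bosons with correlated hopping, arXiv:cond-mat/0507010.

\bibitem{SDLM} K.~P. Schmidt, J. Dorier, A. L\"auchli and F. Mila, Single-particle versus pair condensation of hard-core bosons with correlated hopping, arXiv:cond-mat/0607618.

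\bibitem{Bu} M. Burgher, S. Loddo, L. Vanderstraeten, N. Goldman and I. Amelio, Competition between pair and single-particle superfluidity in bosonic quasi-flat bands: a Gaussian state approach, arXiv:2605.26231.

\bibitem{O1} OpenAI, Ground-state condensation in the dilute hard-sphere gas, preprint, 24 September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, Bose--Einstein condensation at positive temperature in the dilute hard-sphere gas, preprint, 5 October 2026, github.com/openai/math.

\bibitem{BPP} I. Benjamini, R. Pemantle and Y. Peres, Unpredictable paths and percolation, \emph{Ann. Probab.} {\bf26} (1998) 1198.

\bibitem{HM} O. H\"aggstr\"om and E. Mossel, Nearest-neighbor walks with low predictability profile and percolation in $2+\epsilon$ dimensions, \emph{Ann. Probab.} {\bf26} (1998) 1212.

\bibitem{AMMSS} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly and N. Srivastava, Group synchronization on grids, \emph{Math. Stat. Learn.} {\bf1} (2018) 227.

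\bibitem{GS} C. Garban and T. Spencer, Continuous symmetry breaking along the Nishimori line, \emph{J. Math. Phys.} {\bf63} (2022) 093302.

\bibitem{Pa} Y.~M. Park, Bounds on exponentials of local number operators in quantum statistical mechanics, \emph{Commun. Math. Phys.} {\bf94} (1984) 1.

\bibitem{Gi} J. Ginibre, Some applications of functional integration in statistical mechanics, in \emph{Statistical Mechanics and Quantum Field Theory} (Les Houches 1970), Gordon and Breach, 1971.

\bibitem{Ar} H. Araki, On an inequality of Lieb and Thirring, \emph{Lett. Math. Phys.} {\bf19} (1990) 167.

\bibitem{Ke} H. Kesten, Aspects of first passage percolation, in \emph{Lecture Notes in Mathematics} {\bf1180}, Springer, 1986, 125.

\bibitem{Ti} \'A. Tim\'ar, Boundary-connectivity via graph theory, \emph{Proc. Amer. Math. Soc.} {\bf141} (2013) 475.

\bibitem{BS} L.~W. Bruch and K. Sawada, Inequality relating the ground-state energies of two and three bosons, \emph{Phys. Rev. Lett.} {\bf30} (1973) 25.

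\end{thebibliography}
\end{document}
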